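\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nw}{\nabla_{\omega}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Sharp growth of eigensolutions]{Sharp growth of eigensolutions on Riemannian manifolds and the optimal constant in Kato's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of $-\Delta u+Vu=\lambda u$ on an end of a Riemannian manifold when the potential and the mean curvature $\Delta r$ oscillate at the critical size $1/r$. Under an explicit convexity condition, and with no symmetry assumption, we find the optimal exponent in the growth estimate. In particular, on $\R^n$ the condition $\limsup|x||V(x)|\le a$ excludes eigenvalues above $4a^2/\pi^2$, which is the sharp form of Kato's bound $a^2$ in every dimension. We also find, for every $A>0$, the largest possible eigenvalue of the Laplacian on a manifold with a convex end on which $\limsup r|K_{\rm rad}+1|\le 2A$.
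\end{abstract}
\maketitle

\section{Introduction and main results}

Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension $n\ge2$ having an end with radial coordinates. That is, some open set $U$ has smooth, compact, connected boundary, and the outward normal exponential map of $\partial U$ is a diffeomorphism onto $M\setminus\overline U$. On this end we write $r$ for the distance to $\partial U$, $S_r$ for its level sets, $\nabla dr$ for its Hessian, and $\hat g=g-dr\otimes dr$. Adding a constant to $r$ affects none of our statements, so on rotationally symmetric manifolds we measure $r$ from the origin.

The question is how fast a solution of
\begin{equation}\label{eigen}
-\Delta u+Vu=\lambda u
\end{equation}
can decay on the end. Here $V=V_1+V_2$, where $V_1$ is real and locally bounded and $V_2$ is real and $C^1$. By an \emph{eigensolution} we mean a real $H^2_{\rm loc}$ solution of \eqref{eigen} on a set $\{r>r_0\}$ that does not vanish identically. We measure its size by
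\[
M(r)^2=\int_{S_r}u^2\,dx,\qquad N(r)^2=\int_{S_r}\Big|\frac{\partial u}{\partial r}\Big|^2dx .
\]
Our hypotheses are those of Liu \cite{LiuI}, except that $\partial V_2/\partial r$ is only bounded from above:
\begin{gather}
\limsup_{r\to\infty}r|V_1|\le a_1,\qquad \lim_{r\to\infty}V_2=0,\qquad \limsup_{r\to\infty}r\frac{\partial V_2}{\partial r}\le a_2,\label{HV}\\
r\nabla dr\ge(a_3-o(1))\,\hat g,\label{HC}\\
\Delta r=a_4+\frac{a_5}{r}+\frac{\bar\delta(x)}{r},\qquad \limsup_{r\to\infty}|\bar\delta|\le\delta .\label{HM}
\end{gather}
The limits are uniform on $S_r$, and $a_1,a_2,a_4,\delta\ge0$, $a_3>0$, $a_5\in\R$. We always take $\lambda>a_4^2/4$ and put
\[
k=\sqrt{\lambda-a_4^2/4}.
\]
We look for the exponents $\mu$ such that every eigensolution satisfies
\begin{equation}\label{growth}
\lim_{r\to\infty}r^{\mu}\,[M(r)^2+N(r)^2]=\infty .
\end{equation}

On $\R^n$ with $V_2=0$, Kato \cite{Kato} proved that there is no eigenvalue above $a_1^2$. Agmon \cite{Agmon} and Simon \cite{Simon} included the term $V_2$, and the known bound in this case is $\frac14(a_1+\sqrt{a_1^2+2a_2})^2$; see \cite{AHK}. In dimension one, Atkinson and Everitt \cite{AE} lowered Kato's bound to the optimal value $4a_1^2/\pi^2$; see also \cite{Liu1D}, and \cite{CLL} for the recent completion of the discrete problem. Their factor $2/\pi$ is the mean of $|\sin2\theta|$, where $\theta$ is the Pr\"ufer angle of the ordinary differential equation. To our knowledge, this factor has not been obtained for non-radial potentials in higher dimensions.

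On manifolds, following work of Kumura \cite{Ku1}, Liu \cite[Theorem 1.1]{LiuI} proved \eqref{growth} when $a_3>1+\delta$ and
\begin{equation}\label{Liucond}
\delta<\mu<2a_3-\delta,\qquad k^2>\frac{a_2}{\mu-\delta}+\frac{(2a_1+\delta a_4)^2}{4(\mu^2-\delta^2)} .
\end{equation}
For $a_1=a_2=0$, the papers \cite{Ku2,LiuII} dispense with $a_3>1+\delta$, at the price of a stronger condition on $\lambda$. Related criteria are due to Ito and Skibsted \cite{IS}.

Our main result identifies the optimal exponent. Set
\begin{equation}\label{mustar}
b_*=\frac2\pi\cdot\frac{a_1+\delta\sqrt\lambda}{k},\qquad \mu_*=b_*+\frac{a_2}{2k^2}.
\end{equation}

\begin{theorem}{\rm[\textbf{Basic version}]}\label{basic}
Assume \eqref{HV}--\eqref{HM} and $a_3>\mu_*+\delta/2$. Then every eigensolution satisfies \eqref{growth} for every $\mu>\mu_*$.
\end{theorem}

Neither of the two strict inequalities can be made non-strict.

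\begin{theorem}{\rm[\textbf{Sharpness}]}\label{sharp}
{\rm(i)} Let $n\ge2$ and let the constants be given, with $\mu_*>0$ and with either $a_4>0$ or $a_5\ge(n-1)a_3+\delta$. There are a complete rotationally symmetric metric on $\R^n$ and a smooth potential satisfying \eqref{HV}--\eqref{HM}, and a nonzero solution of \eqref{eigen} on the whole manifold, such that
\begin{equation}\label{decay}
r^{\mu_*}[M(r)^2+N(r)^2]=O\big(e^{-\mu_*\sqrt{\log r}}\big).
\end{equation}
In particular, $\lambda$ is an eigenvalue if $\mu_*\ge1$. If $a_1=a_2=0$, one can take $V=0$. If $a_4=\delta=0$ and $a_5=n-1$, one can take the Euclidean metric.

{\rm(ii)} On the Euclidean plane there is a potential with $V_1=o(1/r)$, $V_2=o(1)$ and $\limsup r|\partial V_2/\partial r|\le2$ that has an eigensolution with $\lambda=1$ and $M(r)^2+N(r)^2=O(e^{-r^{1/4}})$. Here $\delta=0$ and $a_3=\mu_*=1$.
\end{theorem}

\begin{corollary}\label{absence}
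Assume \eqref{HV}--\eqref{HM}. If $\mu_*<\min\{1,a_3-\delta/2\}$, then $\lambda$ is not an eigenvalue of $-\Delta+V$.
\end{corollary}

For example, let $V=0$ and let $a_3$ be large. Condition \eqref{Liucond} excludes eigenvalues above $a_4^2/(4(1-\delta^2))$ when $\delta<1$. Corollary \ref{absence} replaces $\delta$ by $2\delta/\pi$ in both places, and Theorem \ref{sharp} shows that this is optimal.

\begin{corollary}\label{euclid}
Let $M=\R^n$ and let $V$, not necessarily radial, satisfy \eqref{HV}. Then $-\Delta+V$ has no eigenvalue larger than
\[
\Lambda=\bigg(\frac{a_1}{\pi}+\sqrt{\frac{a_1^2}{\pi^2}+\frac{a_2}{2}}\,\bigg)^2 ,
\]
and every $\lambda\in(0,\Lambda]$ is an eigenvalue for some such $V$. In particular, the largest possible eigenvalue under $\limsup|x||V(x)|\le a$, $a>0$, is $4a^2/\pi^2$.
\end{corollary}

With less convexity we still obtain an explicit exponent.

\begin{theorem}{\rm[\textbf{Weakly convex version}]}\label{weak}
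Assume \eqref{HV}--\eqref{HM}. Let $0\le\sigma\le1$ and $\delta\le\alpha\le\beta$, with $4k^2(\alpha-\delta)(\beta+\delta)\ge(2a_1+\delta a_4)^2$. If
\[
a_3>\frac{a_2}{2k^2}+\frac\delta2+\sigma b_*+(1-\sigma)\frac\alpha2,\qquad
\mu>\frac{a_2}{2k^2}+\sigma b_*+(1-\sigma)\frac{\alpha+\beta}2,
\]
then every eigensolution satisfies \eqref{growth}.
\end{theorem}

\begin{remark}
Theorem \ref{basic} is the case $\sigma=1$. Taking $\sigma=0$, $\beta$ slightly below $\mu$ and $\alpha=\beta-a_2/k^2$, we see that \eqref{Liucond} alone implies \eqref{growth}. So Theorem \ref{weak} contains Theorem 1.1 of \cite{LiuI} and Theorem 1.1 of \cite{LiuII}. It gives a finite exponent whenever $a_3>\delta+a_2/(2k^2)$.
\end{remark}

Curvature bounds control a combination of $\Delta r$ and its radial derivative. The next theorem makes optimal use of such information.

\begin{theorem}{\rm[\textbf{Mixed version}]}\label{mixed}
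Assume \eqref{HV}, assume \eqref{HC} for every $a_3$, and assume \eqref{HM} with $a_4>0$ and some finite $\delta$. Suppose that, for constants $\gamma,\delta_1\ge0$,
\[
\limsup_{r\to\infty}\Big|\frac{\partial\bar\delta}{\partial r}+\gamma\bar\delta\Big|\le\delta_1 .
\]
Define $\mu_*$ by \eqref{mustar} with $\delta_1/\sqrt{\gamma^2+4k^2}$ in place of $\delta$. Then every eigensolution satisfies \eqref{growth} for every $\mu>\mu_*$. If $\mu_*>0$, this class contains examples as in Theorem \ref{sharp}{\rm(i)}.
\end{theorem}

Let $K_{\rm rad}$ denote the sectional curvature of planes containing $\partial/\partial r$.

\begin{corollary}\label{curv}
Let $A>0$. Suppose that $\nabla dr\ge0$ for large $r$ and $\limsup r|K_{\rm rad}+1|\le2A$. Put $B=2(n-1)A/\pi$. Then $-\Delta$ has no eigenvalue larger than
\[
\Lambda_n(A)=\frac{(n-1)^2}{4}+\frac{B^2-1+\sqrt{(B^2-1)^2+(n-1)^2B^2}}{2},
\]
and every $\lambda\in\big(\frac{(n-1)^2}{4},\Lambda_n(A)\big]$ is an eigenvalue on some such manifold.
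\end{corollary}

The earlier bounds, in \cite{Ku1} and \cite[Theorem 1.11]{LiuI}, require $(n-1)A<1$. As $A\to0$, the latter exceeds $(n-1)^2/4$ by about $(n-1)^4A^2/4$, while $\Lambda_n(A)$ exceeds it by about $(n-1)^4A^2/\pi^2$.

\begin{remark}
Two questions are not settled here. We do not claim that the exponent in Theorem \ref{weak} is optimal when $a_3\le\mu_*+\delta/2$. Also, when $a_2>0$, the examples in Theorem \ref{sharp}(i) use the fact that \eqref{HV} bounds $\partial V_2/\partial r$ from one side only, so we do not know whether a two-sided bound permits a smaller exponent. The second question does not arise when $a_2=0$.
\end{remark}

We follow Kato's scheme, in the form given to it on manifolds in \cite{Ku1,LiuI}. The new step is Theorem \ref{average}, which replaces the Cauchy--Schwarz inequality. We introduce a Pr\"ufer angle along each radial geodesic. This angle need not rotate uniformly, because the tangential Laplacian enters its equation. Two explicit non-quadratic correctors show that the resulting error is at most a fixed multiple of the tangential energy, and the multiple is small enough for the convexity of Euclidean spheres to absorb it.

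Section \ref{prelim} collects the differentiation formulas. In Section \ref{energy} we construct a positive energy function, and in Section \ref{avsec} we prove the averaging inequality. The growth estimates and the corollaries are derived in Section \ref{proofs}, and the examples are built in Section \ref{examples}. Apart from standard elliptic regularity and Riemannian geometry, we use only unique continuation and one comparison lemma.

\section{Preliminaries and derivative lemmas}\label{prelim}

Replacing $g$ by $k^2g$ multiplies $r$ by $k$, divides $\lambda,V,a_2$ by $k^2$, divides $a_1,a_4,\gamma,\delta_1$ by $k$, and leaves $a_3,a_5,\delta$ unchanged. The theorems are invariant under this change, so in their proofs we assume
\[
k=1,\qquad \lambda=1+a_4^2/4 .
\]

Let $u$ be an eigensolution. It is $C^1$ by elliptic regularity, and by unique continuation \cite{Ar} it vanishes on no open set. A prime denotes $\partial/\partial r$, and $\nw,\Delta_\omega$ are the gradient and the Laplacian of $S_r$. As in \cite{LiuI}, choose $\rho(r)$ with $2\rho'=a_4+a_5/r$, and put
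\[
v=e^{\rho}u,\qquad d\nu=e^{-2\rho}dx\ \text{ on }S_r,\qquad m=\Delta r-2\rho'=\bar\delta/r .
\]
We write $\iint$ for integration with respect to $d\nu\,dr$. Since $\rho'$ is bounded,
\begin{equation}\label{equiv}
\int_{S_r}(v^2+v'^2)\,d\nu\asymp M(r)^2+N(r)^2 .
\end{equation}
Equation \eqref{eigen} becomes
\begin{equation}\label{veq}
v''+mv'+\Delta_\omega v+qv=Wv,\qquad q=\lambda-V_2-\rho'^2-\rho'',\quad W=V_1+m\rho' .
\end{equation}
By the hypotheses,
\begin{equation}\label{asym}
q=1+o(1),\qquad rq'\ge-a_2-o(1),\qquad rW=rV_1+\tfrac12a_4\bar\delta+o(1).
\end{equation}
For large $r$ the form $\nabla dr$ is non-negative and its trace $\Delta r$ is bounded, so
\begin{equation}\label{hessbound}
0\le\nabla dr\le C\hat g .
\end{equation}
Finally, $\partial_r\hat g=2\nabla dr$ gives
\begin{gather}
\frac{d}{dr}\int_{S_r}X\,d\nu=\int_{S_r}(X'+mX)\,d\nu,\label{d1}\\
\langle\nw y,\nw w\rangle'=\langle\nw y',\nw w\rangle+\langle\nw y,\nw w'\rangle-2\nabla dr(\nw y,\nw w).\label{d2}
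\end{gather}

\begin{lemma}\label{derE}
Let $\phi=\phi(r)$ have a locally Lipschitz derivative $\psi$. Put $w=e^\phi v$ and
\[
E_\phi(r)=\int_{S_r}\big[w'^2+(q+\psi^2)w^2-|\nw w|^2\big]d\nu .
\]
Then $E_\phi$ is locally absolutely continuous, and
\begin{align*}
E_\phi'=\int_{S_r}\Big[&2\nabla dr(\nw w,\nw w)+4\psi w'^2+(q'+2\psi\psi')w^2+2(W+m\psi+\psi')ww'\\
&+m\big((q+\psi^2)w^2-w'^2-|\nw w|^2\big)\Big]d\nu .
\end{align*}
\end{lemma}

\begin{proof}
Differentiate by \eqref{d1} and \eqref{d2}, and use $-\int_{S_r}\langle\nw w',\nw w\rangle d\nu=\int_{S_r}w'\Delta_\omega w\,d\nu$. These steps hold for $H^2_{\rm loc}$ functions by approximation. Then insert
\[
w''+\Delta_\omega w+(q+\psi^2)w=(2\psi-m)w'+(W+m\psi+\psi')w,
\]
which follows from \eqref{veq}.
\end{proof}

\begin{lemma}\label{commute}
For every compactly supported $y\in H^1$,
\[
\iint\big(-y'\Delta_\omega v+\langle\nw y,\nw v'\rangle\big)=\iint(2\nabla dr-m\hat g)(\nw y,\nw v).
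\]
\end{lemma}

\begin{proof}
For smooth $y$ and $v$, integrate $\frac{d}{dr}\int_{S_r}\langle\nw y,\nw v\rangle d\nu$ in $r$, using \eqref{d1}, \eqref{d2} and Green's formula on $S_r$. Both sides are continuous in $y\in H^1$ and $v\in H^2_{\rm loc}$.
\end{proof}

\section{Construction of the energy function}\label{energy}

Put $\cD=v^2+v'^2+|\nw v|^2$. For a constant $\ell>0$, our energy function is
\begin{equation}\label{defF}
F(r)=r^{-2\ell}E_{\ell\log r}(r)=E_0(r)+\frac1r\int_{S_r}\Big(2\ell vv'+\frac{2\ell^2}{r}v^2\Big)d\nu .
\end{equation}
By \eqref{equiv},
\begin{equation}\label{Fupper}
F(r)\le C[M(r)^2+N(r)^2].
\end{equation}
To prove that $F$ is positive we use subexponential weights, as in \cite{LiuII}, and truncate them at infinity, in the spirit of \cite{FH,IS}.

\begin{theorem}\label{positive}
Suppose $2a_3>2\delta+a_2$. There are $\ell,S,c>0$ such that, for large $r$,
\[
F(r)>0\qquad\text{and}\qquad (r^SF)'\ge c\,r^{S-1}\int_{S_r}\cD\,d\nu .
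\]
\end{theorem}

\begin{proof}
Choose $s_0$ and $\epsilon\in(0,1)$ with $\delta+a_2+4\epsilon<s_0<2a_3-\delta-\epsilon$. Call $\psi$ \emph{admissible} if, almost everywhere,
\[
r\psi\ge\ell,\qquad |r\psi'|\le3\psi,\qquad -r\psi\psi'\le\epsilon(1+\psi^2).
\]
By Lemma \ref{derE}, \eqref{HC} and \eqref{asym}, there are $r_0$ and $C_0$, independent of $\ell$ and $\psi$, such that for admissible $\psi$ and $r\ge r_0$,
\[
rE_\phi'+s_0E_\phi\ge\int_{S_r}\Big[\epsilon|\nw w|^2+4\ell w'^2+2\epsilon(1+\psi^2)w^2-C_0\sqrt{1+\psi^2}\,|ww'|\Big]d\nu .
\]
Fix $\ell$ by $4\ell=\epsilon+C_0^2/(4\epsilon)$. Then
\begin{equation}\label{mono}
(r^{s_0}E_\phi)'\ge\epsilon\,r^{s_0-1}\int_{S_r}\big(w^2+w'^2+|\nw w|^2\big)d\nu .
\end{equation}
Increase $r_0$ so that $\ell^2\le\epsilon r_0^2$. Then $\psi=\ell/r$ is admissible on $[r_0,\infty)$, and \eqref{mono} gives the differential inequality with $S=s_0+2\ell$.

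For positivity, take $r_1\ge r_0$ with $\int_{S_{r_1}}v^2d\nu>0$. Since
\[
e^{-2\phi}E_\phi=\int_{S_r}\big[(v'+\psi v)^2+(q+\psi^2)v^2-|\nw v|^2\big]d\nu,
\]
there is $\tau>0$ such that $E_\phi(r_1)>0$ whenever $\psi(r_1)\ge\tau r_1^{-\epsilon}$. Choose $r_2>r_1$ with $3\tau^2r_2^{-2\epsilon}\le\epsilon$, and let
\[
\psi(r)=\max\big\{\ell/r,\ \tau r^{-\epsilon}\min\{1,r_2^2/r^2\}\big\}.
\]
This function is piecewise equal to $\ell/r$, to $\tau r^{-\epsilon}$, or (only for $r\ge r_2$) to $\tau r_2^2r^{-2-\epsilon}$. On these pieces $-r\psi\psi'$ is at most $\epsilon$, $\epsilon\psi^2$ and $\epsilon$ respectively, so $\psi$ is admissible. By \eqref{mono}, $E_\phi>0$ on $[r_1,\infty)$. For large $r$ we have $\psi=\ell/r$, and there $E_\phi$ is a positive constant times $r^{2\ell}F$.
\end{proof}

\section{The averaging inequality}\label{avsec}

In the $(v,p)$-plane we use polar coordinates and the rotation field
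\[
v=R\sin\theta,\qquad p=R\cos\theta,\qquad \cL=p\,\partial_v-v\,\partial_p=\partial_\theta .
\]
Let $\kappa=1-2/\pi$ and $\eta=\pi^2/128$. We will need the numerical inequality
\begin{equation}\label{numeric}
\tfrac32\kappa+\eta<0.63<\tfrac2\pi .
\end{equation}

\begin{lemma}\label{corrector}
For each $\theta_0\in\R$ there are $G\in C^1(\R^2)$ and $H\in C^1(\R^2\setminus\{0\})$, positively homogeneous of degrees $2$ and $1$, such that
\begin{gather}
\cL G=R^2\Big(|\cos2(\theta-\theta_0)|-\frac2\pi\Big),\qquad \cL H=G_p,\label{GH}\\
H_p\le\kappa,\qquad |H_v|\le\sqrt{2\kappa(\kappa-H_p)}+\eta .\label{Hbounds}
\end{gather}
\end{lemma}

\begin{proof}
Write $\theta=\vartheta+x$ with $\vartheta\in\theta_0+\frac\pi2\mathbb Z$ and $|x|\le\pi/4$, so that $|\cos2(\theta-\theta_0)|=\cos2x$. Define $G=R^2\Phi(\theta)$ and $H=R\Psi(\theta)$ by
\[
\Phi=\frac12\sin2x-\frac2\pi x,\qquad
\Psi=2\sqrt2\cos\vartheta-\cos(\vartheta-x)-\frac4\pi x\sin\theta-\frac6\pi\cos\theta .
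\]
At both $x=\pi/4$ and $x=-\pi/4$ we have $\Phi=0$, $\Phi_\theta=-2/\pi$ and $\Psi=(2-6/\pi)\cos\theta$. So $\Phi$ is $C^1$, $\Psi$ is continuous, and both are $2\pi$-periodic. Moreover
\[
\Psi_\theta=\sin(x-\vartheta)+\frac2\pi\sin\theta-\frac4\pi x\cos\theta=2\Phi\cos\theta-\Phi_\theta\sin\theta=\frac{G_p}{R}.
\]
Hence $\Psi$ is $C^1$, and \eqref{GH} holds.

Next, $H_p+iH_v=e^{i\theta}(\Psi+i\Psi_\theta)=z(x)+e^{2i\vartheta}Z(x)$, where
\[
z=\sqrt2e^{ix}-\frac4\pi(1+ix),\qquad Z=\sqrt2e^{ix}-1-\frac2\pi e^{2ix}.
\]
For all real $\vartheta$ and $x$, with $\theta=\vartheta+x$, we have the identity
\[
\kappa-\re(z+e^{2i\vartheta}Z)=(\cos\theta-\sqrt2\cos\vartheta)^2+\Big(\frac4\pi-1\Big)\cos^2\theta .
\]
It gives $H_p\le\kappa$. Since $\vartheta$ is arbitrary in it, it also gives $\re z+|Z|\le\kappa$. The expression
\[
|Z|^2=\big(\sqrt2-(1+\tfrac2\pi)\cos x\big)^2+\kappa^2(1-\cos^2x)
\]
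is convex in $\cos x\in[1/\sqrt2,1]$. Its values at the endpoints are $\kappa^2$ and $(1+\frac2\pi-\sqrt2)^2<\kappa^2$, so $|Z|\le\kappa$. With $\zeta=e^{2i\vartheta}Z$ we obtain
\[
(\im\zeta)^2=(|Z|+\re\zeta)(|Z|-\re\zeta)\le2\kappa(\kappa-\re z-\re\zeta)=2\kappa(\kappa-H_p).
\]
Finally, $\im z=\sqrt2\sin x-4x/\pi$ is odd and vanishes at $0$ and $\pi/4$. Its second derivative has modulus at most $1$ between these points. Therefore $|\im z|\le\frac18(\pi/4)^2=\eta$.
\end{proof}

We return to the eigensolution and put
\[
p=v',\qquad f=-\Delta_\omega v,\qquad \cB=f^2+|\nw p|^2,\qquad \cC=\nabla dr(\nw v,\nw v).
\]
Now $R$ and $\theta$ are functions on the end, and \eqref{veq} reads
\begin{equation}\label{system}
v'=p,\qquad p'=-v+f+\xi,\qquad \xi=(1-q+W)v-mp=o(1)R .
\end{equation}
For a compactly supported Lipschitz function $\chi(r)$, write
\[
[X]=\iint\chi^2X,\qquad P=[p^2],\qquad T=[|\nw v|^2]=[vf].
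\]
Let $I$ and $J$ be quantities depending on $\chi$. We write $I\preceq J$ if for every $\epsilon>0$ there are $r_\epsilon$ and $C_\epsilon$ such that
\[
I\le J+\epsilon[\cD+r\cC]+C_\epsilon\iint\chi'^2\cD\qquad\text{for all $\chi$ supported in }(r_\epsilon,\infty).
\]
We write $I\approx J$ if both $I\preceq J$ and $J\preceq I$. By \eqref{d1}, $[X']=-[mX]-2\iint\chi\chi'X$. Hence
\begin{equation}\label{null}
[X']\approx0\qquad\text{if }X\in W^{1,1}_{\rm loc}\text{ and }|X|\le C\cD .
\end{equation}
Taking $X=vp$ and using \eqref{system}, we find
\begin{equation}\label{equipart}
[v^2]\approx P+T,\qquad [R^2]\approx2P+T,\qquad [\cD]\approx2(P+T).
\end{equation}

\begin{theorem}\label{average}
We have $[\cB]\approx T$, and for every $\theta_0$,
\[
\big[R^2|\cos2(\theta-\theta_0)|\big]\preceq\frac4\pi(P+T).
\]
\end{theorem}

\begin{proof}
First let $H\in C^1(\R^2\setminus\{0\})$ be any positively homogeneous function of degree one. It is Lipschitz, so $H(v,p)\in H^1_{\rm loc}$. The gradients of $v$, $p$ and $H(v,p)$ vanish almost everywhere on $\{R=0\}$. So the chain rule holds almost everywhere if we set $\theta=0$ on that set, and $H(v,p)'=\cL H+H_p(f+\xi)$. Apply Lemma \ref{commute} with $y=\chi^2H(v,p)$:
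\begin{align*}
I_H&:=\big[f\,\cL H+H_p\cB+H_v\langle\nw v,\nw p\rangle\big]\\
&\phantom{:}=-2\iint\chi\chi'Hf-[H_p\xi f]+\big[(2\nabla dr-m\hat g)(\nw H,\nw v)\big].
\end{align*}
Here $|H|\le CR$ and $|\nw H|^2\le C(\cB+\cD)$. By \eqref{hessbound} and the Cauchy--Schwarz inequality for the form $\nabla dr$,
\[
|\nabla dr(\nw H,\nw v)|\le C|\nw H|\,\cC^{1/2}\le Cr^{-1/2}(\cB+\cD+r\cC).
\]
Consequently, for each $\epsilon>0$ and all $\chi$ supported far enough out,
\begin{equation}\label{IH}
|I_H|\le\epsilon[\cB+\cD+r\cC]+C_\epsilon\iint\chi'^2\cD .
\end{equation}
For $H=p$ we have $I_H=[\cB]-T$. The number $[\cB]$ is finite, so we may absorb it and obtain $[\cB]\le C[\cD+r\cC]+C\iint\chi'^2\cD$. Inserting this into \eqref{IH} shows that $I_H\approx0$ for every $H$. In particular $[\cB]\approx T$.

Now take $G$ and $H$ from Lemma \ref{corrector}. We have $G(v,p)'=\cL G+G_p(f+\xi)$. So \eqref{null} and $I_H\approx0$ give
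\[
[\cL G]\approx-[fG_p]=-[f\,\cL H]\approx\big[H_p\cB+H_v\langle\nw v,\nw p\rangle\big].
\]
Let $d=\kappa-H_p\ge0$. By \eqref{Hbounds}, the last integrand is at most
\[
\kappa\cB-d|\nw p|^2+(\sqrt{2\kappa d}+\eta)|\nw v||\nw p|\le\Big(\kappa+\frac\eta2\Big)\cB+\frac{\kappa+\eta}{2}|\nw v|^2 .
\]
Hence $[\cL G]\preceq(\frac32\kappa+\eta)T\le\frac2\pi T$, by \eqref{numeric}. By \eqref{GH} and \eqref{equipart},
\[
\big[R^2|\cos2(\theta-\theta_0)|\big]\preceq\frac2\pi(2P+T)+\frac2\pi T .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{basic}, \ref{weak}, \ref{mixed} and the corollaries}\label{proofs}

In each of the three theorems $2a_3>2\delta+a_2$, because $b_*\ge\delta/2$ and $\alpha\ge\delta$. So Theorem \ref{positive} applies, and we fix $F$ as given there. We first show that an averaged monotonicity is enough.

\begin{lemma}\label{pointwise}
Let $s>0$. Suppose that, for some $c_1>0$ and $c_2<2a_3$,
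\begin{equation}\label{goal}
\int\chi^2(rF'+sF)\,dr\succeq2[r\cC]+c_1P-c_2T .
\end{equation}
Then \eqref{growth} holds for every $\mu>s$.
\end{lemma}

\begin{proof}
By \eqref{HC} and \eqref{equipart}, the right side of \eqref{goal} is $\succeq2c[\cD+r\cC]$ for some $c>0$. So, for $\chi$ supported far enough out,
\[
\int\chi^2(rF'+sF)\,dr\ge c[\cD]-C\iint\chi'^2\cD .
\]
Put $\chi=r^{(s-1)/2}\zeta$. Since $\chi'^2\le2r^{s-1}\zeta'^2+Cr^{-2}\chi^2$, we get, again far enough out,
\begin{equation}\label{zeta}
-\int(\zeta^2)'\,r^sF\,dr\ge-C\iint r^{s-1}\zeta'^2\cD .
\end{equation}
By Theorem \ref{positive}, for large $t$,
\[
2^{-S}F(t)\le F(r)\le2^SF(2t)\quad(t\le r\le2t),\qquad \iint_{t\le r\le2t}\cD\le CtF(2t).
\]
Let $t_0$ be large and $t\ge2t_0$. Let $\zeta$ equal $1$ on $[2t_0,t]$, vanish outside $[t_0,2t]$, and be linear on the two remaining intervals. Then \eqref{zeta} gives
\[
Ct^sF(2t)\ge t_0^s\big(cF(t_0)-Ct_0^{-2}F(2t_0)\big),
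\]
with positive constants independent of $t_0$ and $t$.

If $F(2t_0)\le F(t_0)$ for arbitrarily large $t_0$, we can fix $t_0$ so that the right side is positive. Otherwise $F(2t)>F(t)$ for all large $t$, and then $F$ is eventually bounded below by its positive minimum on one dyadic interval. In both cases $\liminf r^sF(r)>0$, and \eqref{Fupper} completes the proof.
\end{proof}

To verify \eqref{goal}, put
\[
Q=v^2-p^2+a_4vp=R^2\Big(\frac{a_4}{2}\sin2\theta-\cos2\theta\Big)=\sqrt\lambda\,R^2\cos2(\theta-\theta_0),
\]
with a suitable $\theta_0$. Lemma \ref{derE} with $\phi=0$ and \eqref{asym} give
\[
rE_0'\ge\int_{S_r}\big(2r\cC-a_2v^2-\delta|\nw v|^2-2a_1|vp|+\bar\delta Q-o(1)\cD\big)d\nu .
\]
By \eqref{equipart}, $\int\chi^2E_0\,dr\approx2P$. By \eqref{defF}, $F=E_0+X(r)/r$ with $|X|\le C\int_{S_r}\cD\,d\nu$. The second term contributes $X'+(s-1)X/r$ to $rF'+sF$. After an integration by parts, its integral against $\chi^2$ is $\approx0$. Therefore
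\begin{equation}\label{master}
\int\chi^2(rF'+sF)\,dr\succeq2[r\cC]+(2s-a_2)P-(a_2+\delta)T-\big[2a_1|vp|-\bar\delta Q\big].
\end{equation}

\begin{proof}[\textbf{Proof of Theorems \ref{basic} and \ref{weak}}]
The last bracket in \eqref{master} is $\preceq[Y]$, where $Y=2a_1|vp|+\delta|Q|$. Since $2|vp|=R^2|\sin2\theta|$, Theorem \ref{average} gives
\[
[Y]\preceq\frac4\pi(a_1+\delta\sqrt\lambda)(P+T)=2b_*(P+T).
\]
On the other hand, $(\alpha+\delta)(\beta-\delta)\ge(\alpha-\delta)(\beta+\delta)\ge\frac14(2a_1+\delta a_4)^2$. Hence
\[
Y\le(2a_1+\delta a_4)|vp|+\delta|v^2-p^2|\le\alpha v^2+\beta p^2,
\]
and so $[Y]\preceq(\alpha+\beta)P+\alpha T$. Combining the two bounds with weights $\sigma$ and $1-\sigma$, we obtain \eqref{goal} with
\[
c_1=2s-a_2-2\sigma b_*-(1-\sigma)(\alpha+\beta),\qquad c_2=a_2+\delta+2\sigma b_*+(1-\sigma)\alpha .
\]
By hypothesis $c_2<2a_3$, and $c_1>0$ for $s<\mu$ close to $\mu$. Lemma \ref{pointwise} proves Theorem \ref{weak}, and $\sigma=1$ gives Theorem \ref{basic}.
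\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mixed}}]
The examples are in Section \ref{examples}; here we prove \eqref{growth}. The quadratic form
\[
\widetilde Q=\sqrt\lambda\,R^2\re\frac{e^{2i(\theta-\theta_0)}}{\gamma-2i}
\]
satisfies $\gamma\widetilde Q-\cL\widetilde Q=Q$. So \eqref{null} with $X=\bar\delta\widetilde Q$ gives
\[
[\bar\delta Q]\approx[(\bar\delta'+\gamma\bar\delta)\widetilde Q]+[\bar\delta\widetilde Q_pf].
\]
Fix $s\in(\mu_*,\mu)$ and $0<\epsilon_1<s-\mu_*$. For a suitable $C_1$ we have $|\bar\delta\widetilde Q_pf|\le\epsilon_1R^2+C_1\cB$. Both parts of Theorem \ref{average} now give
\[
\big[2a_1|vp|-\bar\delta Q\big]\preceq\bigg(\frac4\pi\Big(a_1+\frac{\delta_1\sqrt\lambda}{\sqrt{\gamma^2+4}}\Big)+2\epsilon_1\bigg)(P+T)+C_1T .
\]
Thus \eqref{master} implies \eqref{goal} with $c_1=2(s-\mu_*-\epsilon_1)>0$ and a finite $c_2$. Since $a_3$ is arbitrary, Lemma \ref{pointwise} applies.
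\end{proof}

In the corollaries $k$ is no longer normalized.

\begin{proof}[\textbf{Proof of Corollary \ref{absence}}]
Suppose $\lambda$ has an eigenfunction $u$, which we may take real. By unique continuation it is an eigensolution on the end. Since $V$ is bounded near infinity, Caccioppoli's inequality shows that $\nabla u$ is square integrable there. So $\int^\infty(M^2+N^2)\,dr<\infty$, which contradicts \eqref{growth} with $\mu=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{euclid}}]
Here $a_3=1$, $a_4=\delta=0$ and $a_5=n-1$. Thus $\mu_*=\frac{2a_1}{\pi\sqrt\lambda}+\frac{a_2}{2\lambda}$, which is less than $1$ exactly when $\lambda>\Lambda$. Apply Corollary \ref{absence} and Theorem \ref{sharp}(i). When $a_2=0$, the example constructed below has $V_2=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{curv}}]
We use the following comparison result (\cite{Ku1}; see \cite[Lemma 4.5]{LiuI}). If $\nabla dr\ge0$ on $S_{r_0}$ and $|K_{\rm rad}+1|\le C/r<1$ for $r\ge r_0$, then $\nabla dr-\hat g=O(1/r)$.

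Hence \eqref{HC} holds for every $a_3$, and \eqref{HM} holds with $a_4=n-1$, $a_5=0$ and bounded $\bar\delta$. The Riccati equation $(\Delta r)'+|\nabla dr|^2+{\rm Ric}(\partial_r,\partial_r)=0$ gives
\begin{equation}\label{riccati}
\bar\delta'+2\bar\delta=-r\big({\rm Ric}(\partial_r,\partial_r)+n-1\big)+O(1/r).
\end{equation}
So Theorem \ref{mixed} applies with $\gamma=2$ and $\delta_1=2(n-1)A$, and
\[
\mu_*=\frac{B\sqrt\lambda}{k\sqrt{1+k^2}} .
\]
We have $\mu_*<1$ exactly when $k^4+(1-B^2)k^2>B^2(n-1)^2/4$, that is, when $\lambda>\Lambda_n(A)$. Such a $\lambda$ is not an eigenvalue, by the proof of Corollary \ref{absence}.

If $\mu_*\ge1$, Theorem \ref{mixed} provides a rotationally symmetric example with $V=0$ and eigenvalue $\lambda$. On it $\nabla dr=\frac{\Delta r}{n-1}\hat g$ and ${\rm Ric}(\partial_r,\partial_r)=(n-1)K_{\rm rad}$. So \eqref{riccati} holds and gives the required curvature bound.
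\end{proof}

\section{Proof of Theorem \ref{sharp} and the examples in Theorem \ref{mixed}}\label{examples}

The first construction uses coefficients of sign type in the Pr\"ufer angle, as in \cite{AE,Liu1D}. To reach the endpoint we give them a slowly vanishing excess; compare \cite{CLL}.

\begin{proof}[\textbf{Proof of Theorem \ref{sharp}(i) and of the last assertion of Theorem \ref{mixed}}]
Let $k=1$, and regard $Q$ and $\widetilde Q$ as functions of $\theta$ by setting $R=1$. Define $\pi$-periodic functions
\[
Y_1^0=-a_1\sgn\sin2\theta,\qquad Y_2^0=a_2\Big(\theta-\frac\pi2\Big)\ \ (0\le\theta<\pi),\qquad Y_3^0=-\delta\sgn Q .
\]
For Theorem \ref{mixed}, let $Y_3^0$ be instead a $\pi$-periodic Lipschitz solution of
\[
\partial_\theta Y_3^0+\gamma Y_3^0=-\delta_1\sgn\widetilde Q .
\]
Such a solution exists also for $\gamma=0$, since the right side has mean zero. Integration by parts shows that $Y_3^0Q$ and $-\delta_1|\widetilde Q|$ then have the same mean. The mean of $Y_2^0\sin2\theta$ is $-a_2/2$. So in both cases $(Y_1^0+Y_2^0)\sin2\theta+Y_3^0Q$ has mean $-\mu_*$.

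Let $\varphi_\epsilon$ be a standard even, non-negative mollifier. Put
\[
Y_i(r,\theta)=(1+\epsilon)(Y_i^0*\varphi_\epsilon)(\theta),\qquad \epsilon=(\log r)^{-1/2}.
\]
These functions are smooth, and they satisfy $|Y_i|\le(1+\epsilon)\sup|Y_i^0|$, $\partial_rY_i=O(1/r)$ and $\partial_\theta Y_2\le(1+\epsilon)a_2$.

For radial functions on the metric $dr^2+h(r)^2g_{S^{n-1}}$, the system \eqref{system} is
\begin{equation}\label{prufer}
\theta'=1-\Omega\sin^2\theta+m\sin\theta\cos\theta,\qquad(\log R^2)'=\Omega\sin2\theta-2m\cos^2\theta,
\end{equation}
where $\Omega=1-q+W$. Substitute
\[
V_1=Y_1(r,\theta)/r,\qquad V_2=Y_2(r,\theta)/r,\qquad\bar\delta=Y_3(r,\theta).
\]
The first equation of \eqref{prufer} becomes a scalar equation $\theta'=1+O(1/r)$ with smooth right side. Solve it on $[r_0,\infty)$, with $r_0$ large. This defines $V_1,V_2,\bar\delta$ as functions of $r$. It then defines $R$ and $u$, and it defines $h$ through $(n-1)h'/h=a_4+(a_5+\bar\delta)/r$, each up to a constant factor.

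Since $rV_2'=\theta'\partial_\theta Y_2+O(1/r)\le a_2+o(1)$, conditions \eqref{HV} and \eqref{HM} hold. Condition \eqref{HC} follows from $r\nabla dr=\frac{a_4r+a_5+\bar\delta}{n-1}\hat g$. In the mixed case $\partial_\theta Y_3$ is bounded, so $|\bar\delta'+\gamma\bar\delta|\le(1+\epsilon)\delta_1+O(1/r)$.

Let $J=R^2\nu(S_r)\asymp M^2+N^2$. By \eqref{d1} and \eqref{prufer},
\[
(\log J)'=\frac{\Theta(r,\theta)}{r}+O(r^{-2}),\qquad \Theta=\Big(Y_1+Y_2+\frac{a_4a_5}{2}\Big)\sin2\theta+Y_3Q .
\]
Mollification multiplies the second Fourier coefficients by $1+O(\epsilon^2)$. So the mean of $\Theta$ in $\theta$ is $\bar\Theta=-\mu_*(1+\epsilon+O(\epsilon^2))$. The function $\Theta_1=\int_0^\theta(\Theta-\bar\Theta)\,d\theta$ is periodic and bounded, and along the solution $(\Theta_1/r)'=(\Theta-\bar\Theta)/r+O(r^{-2})$. Integrating, we get
\[
\log J=-\mu_*\log r-2\mu_*\sqrt{\log r}+O(\log\log r),
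\]
which implies \eqref{decay}.

It remains to fill in the ball $r\le r_0$. Choose $\theta(r_0)$ so that $u(r_0)>0>u'(r_0)$. Extend $V_1$ and $V_2$ smoothly so that they vanish near $0$, using the zero extension for a function that is zero. Extend $u$ smoothly so that $u'<0$ on $(0,r_0]$ and so that, near $0$, it is a large multiple of the regular radial solution of the Euclidean equation $-\Delta u=\lambda u$. Define $h$ on $(0,r_0]$ by
\[
(n-1)h'/h=-(u''+(\lambda-V)u)/u' .
\]
Then $h'/h=1/r$ near $0$, and we fix the free factor in $h$ so that $h=r$ there. The metric is smooth and complete, and $u$ solves \eqref{eigen} everywhere.

If $a_4=\delta=0$ and $a_5=n-1$, we may instead keep $h=r$. In that case we extend $u$ to a smooth positive function on the ball and set $V=\lambda+\Delta u/u$ there.
\end{proof}

The second construction passes from one angular mode to the next, an idea familiar from Meshkov's example \cite{Me}. A quadratic correction keeps the potential real and smooth across the nodal set.

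\begin{proof}[\textbf{Proof of Theorem \ref{sharp}(ii)}]
Use polar coordinates $(r,\omega)$ on $\R^2$. For large $j$ let $r_j=j^4$, $I_j=[r_j,r_{j+1}]$ and $L_j=|I_j|\sim4j^3$. Choose a smooth function $b(r)$ with bounded derivatives such that $0\le b'\le2$ and $b=r_j$ on the first third of each $I_j$. Put $V_2=1-b^2/r^2$. Then $V_2\to0$ and $rV_2'=2-2b'+o(1)$, as required.

We construct a smooth function $W_0(r)$ and solutions $y_j$ of
\begin{equation}\label{modes}
y_j''=\Big(\frac{r_j^2-b^2}{r^2}+W_0\Big)y_j\quad\text{on }I_{j-1}\cup I_j,\qquad 0\le y_j'(r_j)\le y_j(r_j)=2^{-j}.
\end{equation}
Suppose the data of $y_j$ at $r_j$ are given; for the first index we choose them freely and work on $I_j$ only. Fix a smooth non-decreasing function $\varsigma$ equal to $0$ on $(-\infty,\frac18]$ and to $1$ on $[\frac14,\infty)$. On the first third of $I_j$ put
\[
y_j=\big(y_j(r_j)+y_j'(r_j)(r-r_j)\big)\exp\Big(-\sqrt j\,\varsigma\Big(\frac{r-r_j}{L_j}\Big)\Big),\qquad W_0=\frac{y_j''}{y_j}=O(j^{-5}).
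\]
On the rest of $I_j$ put $W_0=0$ and continue $y_j$ by \eqref{modes}. There $b^2-r_j^2$ is non-negative and non-decreasing. So $\mathcal E=y_j^2+r^2y_j'^2/(1+b^2-r_j^2)$ satisfies $\mathcal E'\le3\mathcal E/r$, and therefore
\begin{equation}\label{small1}
|y_j|+|y_j'|\le Cj^4e^{-\sqrt j}\,2^{-j}\quad\text{on the last two thirds of }I_j .
\end{equation}
Next let $y_{j+1}$ solve its equation on $I_j$ with $y_{j+1}'(r_j)=0$ and $y_{j+1}(r_{j+1})=2^{-j-1}$. The coefficient in this equation lies in $[0,1]$, and it is at least $1/j$ on the first third of $I_j$. Hence $0\le y_{j+1}'\le y_{j+1}$ on $I_j$, which continues the induction. Comparison with a hyperbolic cosine gives
\begin{equation}\label{small2}
y_{j+1}\le e^{-j^2}2^{-j}\quad\text{on }[r_j,r_j+1].
\end{equation}

On $I_j$ define
\[
v=\zeta_1\,y_j\cos(r_j\omega)+\zeta_2\,y_{j+1}\cos(r_{j+1}\omega).
\]
Here $\zeta_1(r)$ and $\zeta_2(r)$ are translates of fixed smooth cutoffs: $\zeta_2$ rises from $0$ to $1$ inside $(r_j,r_j+1)$, and $\zeta_1$ falls from $1$ to $0$ inside $(r_{j+1}-1,r_{j+1})$. Then $v$ is smooth. Let
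\[
\cP_0=\partial_r^2+r^{-2}\partial_\omega^2,\qquad \cP=\cP_0+b^2/r^2-W_0 .
\]
The function $\cP v$ is supported inside the annuli $|r-r_j|<1$. On such an annulus $y_j\asymp2^{-j}$. By \eqref{modes}--\eqref{small2}, the Euclidean $C^4$ norm of $v-y_j\cos(r_j\omega)$ there is $O(2^{-j}j^{-8})$. Thus $v^2+|\nabla v|^2\asymp4^{-j}$ and $\|v\|_{C^3}=O(2^{-j})$. Put
\[
z=-\frac{\cP v}{2|\nabla v|^2+v^2}
\]
on the annuli and $z=0$ elsewhere. Then $z$ is smooth, and its $C^2$ norm on the $j$th annulus is $O(2^jj^{-8})$. The function $\tilde v=v(1+zv)$ satisfies
\[
\cP\tilde v=v\,\big(-zv+2z\,\cP_0v+4\langle\nabla z,\nabla v\rangle+v\,\cP z\big)=W_1\tilde v,
\]
where $W_1$ is smooth, real and $O(r^{-2})$.

Hence, for large $r$, $u=r^{-1/2}\tilde v$ solves \eqref{eigen} with $\lambda=1$ and
\[
V_1=W_0+W_1+\frac{1}{4r^2}=O(r^{-5/4}).
\]
On $I_j$ we have $M^2+N^2=O(j^84^{-j})=O(e^{-r^{1/4}})$.
\end{proof}

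\end{document}
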